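\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{corollary}[subsection]{Corollary}
\newtheorem*{maintheorem}{Main theorem}
\theoremstyle{definition}
\newtheorem{definition}[subsection]{Definition}
\newtheorem{example}[subsection]{Example}

\newcommand{\CC}{\mathbb C}
\newcommand{\RR}{\mathbb R}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\OO}{\mathcal O}
\newcommand{\EE}{\mathcal E}
\newcommand{\PP}{\mathcal P}
\newcommand{\Diff}{\operatorname{Diff}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\nvol}{\widehat{\operatorname{vol}}}
\newcommand{\Sing}{\operatorname{Sing}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\ord}{\operatorname{ord}}
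\newcommand{\ddb}{i\partial\bar\partial}
\newcommand{\eps}{\varepsilon}

\title[Positive Ricci curvature on links]{Positive Ricci curvature on links of
three-dimensional log terminal singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the link of every isolated three-dimensional log terminal
singularity carries a metric of positive Ricci curvature. This removes the
assumption of quasihomogeneity from a theorem of Boyer, Galicki and Nakamaye in
this dimension. We also bound the volume of such metrics from below by the
normalized volume of the singularity, with the best possible constant.
\end{abstract}
\maketitle

\section*{\bf Introduction}

This paper deals with the Riemannian geometry of links of three-dimensional log
terminal singularities. The {\it link} of an isolated singularity
$(X,0)\subset(\CC^N,0)$ is the intersection of $X$ with a small sphere. In
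dimension three the {\it normalized volume} is
$\nvol(X,0)=\inf A_X(w)^3\vol(w)$, where $w$ runs over the real valuations
centered at $0$ and $A_X$ is the log discrepancy \cite{Li}. We prove the
following.

\begin{maintheorem}
Let $(X,0)$ be an isolated three-dimensional log terminal singularity and let
$L$ be its link.
\begin{enumerate}
\item The manifold $L$ has a Riemannian metric of positive Ricci curvature.
\item For every $b<1$ there is a metric $g$ on $L$ such that
$$\Ric(g)>4g,\qquad \Vol(L,g)>b\cdot\frac{\pi^3}{27}\,\nvol(X,0).$$
\end{enumerate}
\end{maintheorem}

\begin{proof}
The first statement is contained in corollary \ref{cor}. By propositions
\ref{delta} and \ref{ricci} there are purely log terminal blow-ups for which
the number $\beta$ of that corollary is arbitrarily close to 1. Together with
inequality \eqref{eq-vol} this gives the second statement.
\end{proof}

The constant cannot be improved. An isolated quotient singularity $\CC^3/H$ has
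normalized volume $27/|H|$, and Bishop's inequality then excludes $b=1$.

If $(X,0)$ is quasihomogeneous, then $L$ is a Seifert bundle over a log Del
Pezzo orbifold, and the first statement is due to Boyer, Galicki and Nakamaye
\cite{BGN}. Koll\'ar \cite{Ko} found strong restrictions on the topology of
these bundles, and he closed his paper with open questions on the links of
three-dimensional log terminal singularities. General links do not obey his
restrictions (example \ref{ex1}), so their metrics cannot all come from
Sasakian geometry. The finiteness of $\pi_1(L)$, which is necessary by Myers'
theorem, was proved by algebraic methods in \cite{TX}; see also \cite{X1},
\cite{Br}. To our knowledge there was no general existence theorem for the
metric without a $\CC^*$-action.

A purely log terminal blow-up degenerates $L$ to a Sasakian orbifold which is
singular along finitely many circles. We recover $L$ by inserting loops of
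Kronheimer's gravitational instantons \cite{Kr} along these circles. At
distance $r$ from a circle this produces an error of order $r^{-1}$ in the Ricci
tensor. A conformal change then gains a term of order $r^{-3/2}$. The use of
conformal changes to increase Ricci curvature goes back to Aubin \cite{Au} and
Ehrlich \cite{Eh}. In dimension at least four the exceptional divisor need not
be an orbifold, and we do not know whether the theorem remains true.

In \S1 we construct the degeneration of the link. In \S2 we construct the
pieces to be inserted. The gluing is done in \S3, which ends with two examples.
In \S4, needed only for the second statement, we choose the blow-up. The
terminology on singularities of pairs is that of \cite{KM}.

\section{\bf Degeneration of the link given by a purely log terminal blow-up}

By Artin's algebraization theorem we may assume that $X$ is an affine variety
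which is smooth outside $0$.

\begin{definition}
A {\it plt blow-up} is a projective morphism $\varphi\colon(Y,E)\to(X,0)$ with
the following properties: $Y$ is normal, $\varphi$ is an isomorphism over
$X\setminus 0$, $E=\varphi^{-1}(0)$ is a prime divisor, $-E$ is $\QQ$-Cartier
and $\varphi$-ample, and $(Y,E)$ is purely log terminal.
\end{definition}

Such a blow-up always exists; see \cite{Pr}, \cite{Ku1} and, in this form,
\cite[Lemma 1]{X1}. Fix one and write $K_Y+E\sim_\QQ\varphi^*K_X+aE$. Then
$a>0$, and $K_E+\Diff_E(0)\sim_\QQ aE|_E$ is anti-ample. The valuation $\ord_E$
has log discrepancy $a$ and volume $E^3$. Hence
\begin{equation}\label{eq-vol}
a^3E^3\ge\nvol(X,0).
\end{equation}

Let $y\in E$. The divisors $E$ and $K_Y$ generate a finite subgroup in the class
group of the analytic germ $(Y,y)$. Let $V\to(Y,y)$ be the corresponding abelian
cover and let $G$ be its group. We call $V$ a {\it chart}. The cover is \'etale
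in codimension one, and both $K_V$ and the preimage $V_0$ of $E$ are Cartier.
Choose an equation $t$ of $V_0$ such that $t\circ g=\chi(g)t$ for a character
$\chi$ of $G$. Let $G$ act on $V\times\CC^*$ by $g(q,z)=(gq,\chi(g)z)$.

\begin{proposition}\label{chart}
After shrinking $V$ the following statements hold.
\begin{enumerate}
\item $V_0\cong(\CC^2,0)/\Gamma$ for a finite, possibly trivial, group
$\Gamma\subset SL_2(\CC)$. The maps $(\CC^2,0)\to V_0\to E$ define an orbifold
$\EE$ with branch divisor $\Diff_E(0)$.
\item $V\setminus\Sing V_0$ is smooth and $t$ has no critical points on it. In
the metric induced by an embedding of $V$ we have $|dt|/|t|\to\infty$ as
$t\to0$.
\item $G$ acts freely on $(V\setminus\Sing V_0)\times\CC^*$.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) The pair $(V,V_0)$ is plt by \cite[5.20]{KM}. So $V_0$ is a normal log
terminal surface whose canonical divisor is Cartier. Thus it is smooth or Du
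Val. The action of $G$ on $V_0$ is effective, since the cover is unramified
along $E$. It lifts to an effective action on $(\CC^2,0)$ of a group
$\widetilde G$ with $\widetilde G/\Gamma=G$. By adjunction $K_{\CC^2}$ is the
pull-back of $K_E+\Diff_E(0)$, which determines the branch divisor.

(2) Since $Y\setminus E$ is smooth, the cover is \'etale over it by purity. So
$V\setminus V_0$ is smooth and $G$ acts freely on it. At a smooth point of the
Cartier divisor $V_0$ the space $V$ is smooth and $dt\ne0$. Suppose that
$|dt|\le C|t|$ on a sequence in $V\setminus V_0$ converging to a point of $V_0$.
By the curve selection lemma the same inequality holds on a real analytic arc
in $V\setminus V_0$ tending to that point. Then $\log|t|$ is bounded on the arc,
which is absurd.

(3) Let $g$ fix $(q,z)$. Then $\chi(g)=1$, so $g$ preserves $t$. If $q$ is a
smooth point of $V_0$, then linearizing $g$ at $q$ we find a fixed curve
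transversal to $V_0$. In every case $g$ has a fixed point in $V\setminus V_0$,
and therefore $g=1$.
\end{proof}

We replace $Y$ by a small neighborhood of $E$ and put
$$P=\Spec_Y\bigoplus_{k\in\ZZ}\OO_Y(kE).$$
Over $(Y,y)$ we have $P=(V\times\CC^*)/G$. The section $1$ of $\OO_Y(E)$ is a
function $\tau$ on $P$, and $\tau=t/z$ in each chart.

Call $y$ {\it special} if $\Gamma\ne1$. By proposition \ref{chart} the
hypersurface $\{\tau=0\}$ is smooth over a punctured neighborhood of any
$y\in E$, and it is singular over $y$ exactly when $y$ is special. So there are
finitely many special points. Fix a chart at each of them.

Take $m>0$ such that $mE$ is Cartier. A smooth Hermitian metric on $\OO_Y(mE)$
gives a function $\nu$ on $P$ which has the form $|z|e^{\psi}$ in each chart,
with $\psi$ smooth on $V$. We choose it so that $\psi=0$ in the fixed charts at
the special points, shrinking these charts if necessary. For $\eps\ge0$ put
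$$Q=\{\nu=1\}\subset P,\qquad L_\eps=Q\cap\{\tau=\eps\}.$$

Then $L_0$ is the circle orbibundle of $E|_E$ over $\EE$. Its singular set
$\Sigma$ consists of the circles over the special points. Along
$L_0\setminus\Sigma$ the space $Q$ is a manifold and $\tau\colon Q\to\CC$ is a
submersion. Over a neighborhood of a special point
\begin{equation}\label{eq-local}
L_\eps=\{(q,z)\in V\times S^1\mid t(q)=\eps z\}/G .
\end{equation}

\begin{proposition}\label{link}
For small $\eps>0$ the space $L_\eps$ is a manifold diffeomorphic to $L$.
\end{proposition}

\begin{proof}
The projection to $Y$ identifies $\{\tau=\eps\}$ with $Y\setminus E$. It
identifies $L_\eps$ with the level set $\{n_1=\eps\}$ of the function
$n_1=|t|e^\psi$. We may assume that $\OO_Y(-mE)$ is generated by regular
functions $f_1,\dots,f_l$ on $X$. The small level sets of
$n_0=(\sum|f_i|^2)^{1/2m}$ are diffeomorphic to $L$, because the link does not
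depend on the real analytic function defining the point \cite[Ch.~2]{Lo}.

For $s\in[0,1]$ put $n_s=n_0^{1-s}n_1^s$. In a chart $n_s=|t|e^{\psi_s}$, where
$\psi_s$ and $d\psi_s$ are bounded uniformly in $s$. By proposition
\ref{chart}(2) the functions $n_s$ have no critical points in a fixed punctured
neighborhood of $E$. By Ehresmann's theorem the manifolds $\{n_s=\eps\}$ are all
diffeomorphic.
\end{proof}

\section{\bf Ricci-flat fillings of the singular circles}

Fix an orbifold K\"ahler metric $g_T$ on $\EE$. At a special point choose
coordinates on $(\CC^2,0)$ in which $\widetilde G$ is linear and $g_T$ is
standard at the origin. Then $\widetilde G\subset U(2)$. Denote by $h_{\rm e}$
the Euclidean metric on $Z_0=\CC^2/\Gamma$ and by $r$ the distance to the
vertex. For small $\rho>0$ the corresponding circle of $\Sigma$ has the
neighborhood
$$(\{r<2\rho\}\times S^1)/G\subset L_0 .$$
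We write $z=e^{i\theta}$ on $S^1$.

\begin{definition}\label{fill}
A {\it Ricci-flat filling} of this circle consists of the following data.
\begin{enumerate}
\item A smooth fiber bundle $W\to S^1$ with connected fibers $W_\theta$, and a
free action of $G$ on $W$ covering its action on $S^1$.
\item A $G$-equivariant identification over $S^1$ of the complement of a compact
subset of $W$ with $\{r>R\}\times S^1\subset Z_0\times S^1$. This complement is
called the {\it end}. The function $r$ on the end is denoted by $\varrho$, and
the complements of the sets $\{\varrho>R'\}$, $R'\ge R$, are compact.
\item A smooth $G$-invariant family of Ricci-flat metrics $h_\theta$ on the
fibers such that on the end
\begin{equation}\label{eq-decay}
|\nabla^k\partial_\theta^j(h_\theta-h_{\rm e})|\le C_{jk}\,\varrho^{-1-k}
\quad\text{for all } j,k\ge0 .
\end{equation}
\end{enumerate}
\end{definition}

Suppose that every circle of $\Sigma$ has a filling. For small $\lambda>0$ the
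dilation $r=\lambda\varrho$ identifies $\{R<\varrho<2\rho/\lambda\}\subset W$
with $\{\lambda R<r<2\rho\}\times S^1$. Using it we attach
$\{\varrho<2\rho/\lambda\}/G$, including the compact part of $W/G$, to
$L_0\setminus\{r\le\lambda R\}$. Doing so at all circles we get a closed
manifold $M_\lambda$. A change of $\lambda$ only reparametrizes a collar, so the
diffeomorphism type of $M_\lambda$ does not depend on $\lambda$.

\begin{proposition}\label{exist}
There are Ricci-flat fillings for which $M_\lambda$ is diffeomorphic to $L$.
\end{proposition}

\begin{proof}
{\it Step 1. The semiuniversal family.}
Let $\CC^*$ act on $Z_0$ through the homotheties of $\CC^2$. Embed $Z_0$ in
$\CC^3$ so that $G\times\CC^*$ acts linearly. The semiuniversal deformation of
$Z_0$ is a family of affine surfaces $Z_s\subset\CC^3$ over a vector space $B$.
We use two standard facts about it \cite[\S\S2, 8]{Sl}.
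\begin{itemize}
\item The family is equivariant for a linear action of $G\times\CC^*$ on $B$.
The weights of $\CC^*$ on $B$ are twice the degrees of the basic invariants of
the Weyl group. In particular they are at least 4.
\item Every $G$-equivariant deformation of the germ $(Z_0,0)$ is equivariantly
induced from this family. (The passage from formal to convergent maps is given
by \cite{BM}.)
\end{itemize}
Thus $V$ is the germ of $\{(x,t)\mid x\in Z_{\sigma(t)}\}$ for some
$G$-equivariant holomorphic map $\sigma\colon(\CC,0)\to(B,0)$.

Extend $r$ to a $G$-invariant function on $\CC^3$ which is smooth and positive
outside $0$ and is homogeneous of degree 1 under $\RR_{>0}\subset\CC^*$. There is
a $G$-invariant ball $B_1\subset B$, with $\mu\cdot B_1\subset B_1$ for
$0<\mu\le1$, such that for $s\in B_1$ the surface $Z_s$ is smooth along
$\{r=1\}$ and transversal to it. Choose a $G$-invariant connection on the bundle
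with fibers $Z_s\cap\{r=1\}$. Parallel transport along the radii of $B_1$ gives
diffeomorphisms $\Phi_s\colon Z_s\cap\{r=1\}\to Z_0\cap\{r=1\}$. Extend them by
$$\Phi_s(x)=r\cdot\Phi_{r^{-1}\cdot s}(r^{-1}\cdot x),\qquad r=r(x),$$
to all $x\in Z_s$ with $r^{-1}\cdot s\in B_1$. The surface $Z_s$ is smooth at
these points. The map $\Phi$ preserves $r$ and commutes with $G\times\RR_{>0}$.

\smallskip
{\it Step 2. The topology.}
Choose $\rho$ and then $\eps$ so small that the chart contains
$\{r\le2\rho,\ |t|\le\eps\}$ and $\Phi_{\sigma(t)}$ is defined on
$\{r\ge\rho/2\}$ for $|t|\le\eps$. Put
$$W=\{(x,z)\in\CC^3\times S^1\mid x\in Z_{\sigma(\eps z)}\}.$$
The map $(x,z)\mapsto(\Phi_{\sigma(\eps z)}(x),z)$ defines the end, with
$R=\rho/2$. The fibers of $W$ are smooth and $G$ acts freely. For $r\le2\rho$
this is proposition \ref{chart}, and on the end it follows from Step 1. The
fibers are Milnor fibers of $Z_0$, so they are connected. By \eqref{eq-local}
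the part $\{r\le2\rho\}$ of $L_\eps$ coincides with the part $\{r\le2\rho\}$ of
$W/G$.

Remove from $Q$ the sets $\{r<\rho\}$ at all special points. For small $\eps$
the rest is a bundle of compact manifolds with boundary over the segment
$\tau\in[0,\eps]$. On the collars $\{\rho\le r\le2\rho\}$ this bundle is
trivialized by $\Phi$. Patching lifts of $\partial/\partial\tau$ by a partition
of unity, we get a global trivialization which agrees with $\Phi$ near the
boundary. Hence $L_\eps$ is obtained from $L_0\setminus\{r<\rho\}$ by attaching
the pieces $(W\cap\{r\le\rho\})/G$ along $\Phi$. So $M_\lambda\cong L_\eps$, and
$L_\eps\cong L$ by proposition \ref{link}.

\smallskip
{\it Step 3. The metrics.}
The metrics we need are those of \cite{Kr}. To control their dependence on
$\theta$ we obtain them from the Monge--Amp\`ere equation. Let $J_s$ be the
complex structure of $Z_s$ and let $\Omega_s$ be its Poincar\'e residue form. We
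normalize the latter so that
$\Omega_0\wedge\overline\Omega_0=(\frac12\ddb r^2)^2$. Transport $J_s$ and
$\Omega_s$ to $Z_0$ by $\Phi_s$. They depend smoothly on $s$, and they are
homogeneous of degrees 0 and 2. Since the weights on $B$ are at least 4, on the
end of $W$ we get
$$|\nabla^k\partial^j_\theta(J_{\sigma(\eps z)}-J_0)|+
|\nabla^k\partial^j_\theta(\Omega_{\sigma(\eps z)}-\Omega_0)|=O(r^{-4-k}).$$

In particular $r^2$ is strictly plurisubharmonic on the fibers for $r\ge R_0$,
if $R_0$ is large. Take a smooth convex function $\phi$ which is constant on
$(-\infty,R_0^2]$, has positive derivative on $(R_0^2,\infty)$, and is the
identity near $+\infty$. Take also a compactly supported function $\zeta_0(r)$
equal to 1 for $r\le2R_0$, and a $G$-invariant Hermitian norm on $\CC^3$. For
small $c_0>0$ the forms
$$\omega_\theta=\ddb\big(\tfrac12\phi(r^2)+c_0\zeta_0(r)\|x\|^2\big)$$
make up a smooth $G$-invariant family of K\"ahler forms on the fibers. The
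functions $F_\theta=\log(\Omega\wedge\overline\Omega/\omega_\theta^2)$ satisfy
$|\nabla^k\partial_\theta^jF_\theta|=O(r^{-4-k})$.

Let $C^{k,1/2}_\gamma$ be the weighted H\"older space of functions of order
$O(r^\gamma)$. On an asymptotically conical K\"ahler surface $(Z,\omega)$ the
following is true \cite[\S2]{CH}. For $F\in C^\infty_{-3}$ the equation
$(\omega+\ddb u)^2=e^F\omega^2$ has a unique solution $u\in C^\infty_{-1}$.
Moreover, the Laplacian $C^{k+2,1/2}_{-1}\to C^{k,1/2}_{-3}$ is an isomorphism.

Let $u_\theta$ be the solution for $(\omega_\theta,F_\theta)$ and let $h_\theta$
be the metric of $\omega_\theta+\ddb u_\theta$. It is Ricci-flat. The group $G$
preserves $\Omega\wedge\overline\Omega$, so by uniqueness the family $h_\theta$
is $G$-invariant. Trivialize $W$ locally over $S^1$, compatibly with the end.
The linearization of the equation at $u_\theta$ is the Laplacian of $h_\theta$,
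up to a factor. By the implicit function theorem $\theta\mapsto u_\theta$ is a
smooth map to every space $C^{k,1/2}_{-1}$. This gives \eqref{eq-decay}.
\end{proof}

\section{\bf Gluing with a lower bound for the Ricci curvature}

For a metric $g$ and a function $v$ put
$$\PP_gv=3\nabla^2v+(\Delta v)\,g,\qquad\text{where }
\Delta=\operatorname{tr}\nabla^2 .$$
This tensor does not change when $g$ is multiplied by a constant. For a function
$\phi$ of one variable
\begin{equation}\label{eq-chain}
\PP_g\phi(v)=\phi'(v)\,\PP_gv+\phi''(v)\big(3\,dv\otimes dv+|dv|^2g\big).
\end{equation}
In dimension five the formula for a conformal change gives, for a constant
$\alpha$,
\begin{equation}\label{eq-conf}
\begin{aligned}
\Ric(e^{-2\alpha v}g)&=\Ric(g)+\alpha\PP_gv+3\alpha^2(dv\otimes dv-|dv|^2g)\\
&\ge\Ric(g)+\alpha\PP_gv-3\alpha^2|dv|^2g .
\end{aligned}
\end{equation}

Let $W$ be a Ricci-flat filling. After increasing $R$ we extend $\varrho$ to a
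smooth positive $G$-invariant function on $W$ such that the end is
$\{\varrho>R\}$.

\begin{lemma}\label{sub}
There are a constant $c>0$ and a smooth $G$-invariant function $v\ge0$ on $W$,
equal to $\varrho^{1/2}$ outside a compact set, such that on every fiber
$$\PP_{h_\theta}v\ge c\varrho^{-3/2}h_\theta,\qquad
\Delta_{h_\theta}v\ge c\varrho^{-3/2}.$$
\end{lemma}

\begin{proof}
All operators in this proof act along the fibers. The trace of $\PP v$ is
$7\Delta v$, so it is enough to obtain the first inequality.

On Euclidean $\RR^4$ the Hessian of $r^{1/2}$ has the radial eigenvalue
$-\frac14r^{-3/2}$ and the triple eigenvalue $\frac12r^{-3/2}$. Thus
$\Delta r^{1/2}=\frac54r^{-3/2}$, and $\PP r^{1/2}$ has eigenvalues
$\frac12r^{-3/2}$ and $\frac{11}4r^{-3/2}$. By \eqref{eq-decay} there is $R_1>R$
such that $\PP\varrho^{1/2}\ge\frac14\varrho^{-3/2}h_\theta$ for
$\varrho\ge R_1$. Take a smooth convex function $\phi>0$ which is constant on
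$(-\infty,R_1^{1/2}]$, has positive derivative on $(R_1^{1/2},\infty)$, and is
the identity near $+\infty$. Put $v_1=\phi(\varrho^{1/2})$. By \eqref{eq-chain}
we have $\PP v_1\ge0$ everywhere and $\PP v_1>0$ for $\varrho>R_1$.

Put $K=\{\varrho\le R_1+1\}$ and fix $\theta$. A compactly supported
perturbation of $\varrho|_{W_\theta}$ has finitely many critical points. Since
$W_\theta$ is connected, a diffeomorphism moves these points out of $K$. So there
is a function $f$ on $W_\theta$ without critical points in $K\cap W_\theta$. By
\eqref{eq-chain} we have $\PP e^{Nf}>0$ on $K\cap W_\theta$ for large $N$. Cut
this function off outside $K$ and extend it to the nearby fibers. The inequality
persists on these fibers.

The operator $\PP$ commutes with $G$ and with multiplication by functions of
$\theta$. Using a partition of unity on $S^1$ and averaging over $G$, we get a
compactly supported invariant function $v_2\ge0$ with $\PP v_2>0$ on $K$. Put
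$v=v_1+c_1v_2$ with $c_1>0$. Then $\PP v>0$ on $K$. On the rest of the support of
$v_2$ the tensor $\PP v_1$ is uniformly positive, so $\PP v>0$ there too if $c_1$
is small. Outside a compact set $v=\varrho^{1/2}$, and the constant $c$ exists by
compactness.
\end{proof}

\begin{theorem}\label{glue}
Let $g_0$ be an orbifold metric on $L_0$ with $\Ric(g_0)>\kappa g_0$, where
$\kappa\ge0$. Assume that at each circle of $\Sigma$ we have
$g_0=h_{\rm e}+\ell^2d\theta^2$ along $\{r=0\}$, for a constant $\ell>0$. Then
for every $b<1$ the link $L$ has a metric $g$ with $\Ric(g)>\kappa g$ and
$\Vol(L,g)>b\Vol(L_0,g_0)$.
\end{theorem}

\begin{proof}
We work on the manifold $M_\lambda\cong L$ of proposition \ref{exist}. The
construction is the same at all circles, and we describe it at one of them.

\smallskip
{\it Step 1. The glued metric.}
Choose a $G$-invariant connection on $W\to S^1$ which is trivial on the end,
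increasing $R$ if necessary. Extend the metrics $h_\theta$ by zero on horizontal
vectors to a tensor $h$ on $W$. We put $r=\lambda\varrho$ on the whole attached
piece. The tensor $e_0=g_0-h_{\rm e}-\ell^2d\theta^2$ is smooth on the
uniformizing chart in $\CC^2\times S^1$ and vanishes along $r=0$. Hence
\begin{equation}\label{eq-e0}
|\nabla^ke_0|\le Cr^{1-k},\qquad k=0,1,2.
\end{equation}
Let $\zeta\colon\RR\to[0,1]$ be smooth, equal to 0 near $(-\infty,1]$ and to 1
near $[2,\infty)$. On $\{r\le\rho\}$ put
$$g_\lambda=\lambda^2h+\ell^2d\theta^2+\zeta(\varrho/R)\,e_0 .$$
For $r\ge2\lambda R$ this is $g_0+e_\lambda$, where $e_\lambda$ is the difference
between $\lambda^2h$ and the Euclidean metric of the chart of $L_0$. By
\eqref{eq-decay}, $e_\lambda\to0$ smoothly on compact subsets of $\{r>0\}$ as
$\lambda\to0$. Put $g_\lambda=g_0+(1-\zeta(r/\rho))e_\lambda$ on
$\{\rho\le r\le2\rho\}$, and $g_\lambda=g_0$ outside these neighborhoods.

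Fix a smooth function $v_0\ge0$ on $L_0\setminus\Sigma$ equal to $r^{1/2}$ on
$\{r\le\rho\}$. With $v$ from lemma \ref{sub}, put $v_\lambda=\lambda^{1/2}v$ on
$\{r\le\rho\}$ and $v_\lambda=v_0$ elsewhere. For small $\lambda$ this is a smooth
function on $M_\lambda$. For every fixed $r_1>0$ we have
\begin{equation}\label{eq-conv}
(g_\lambda,v_\lambda)\to(g_0,v_0)\quad\text{smoothly outside }\{r<r_1\}.
\end{equation}

\smallskip
{\it Step 2. Estimates near the circle.}
We claim that there are $r_2,c_2,C_2>0$, independent of $\lambda$, such that on
$\{r\le r_2\}$ the tensor $g_\lambda$ is positive definite and
\begin{equation}\label{eq-est}
\Ric(g_\lambda)\ge-\frac{C_2}{r}\,g_\lambda,\qquad
\PP_{g_\lambda}v_\lambda\ge\frac{c_2}{r^{3/2}}\,g_\lambda,\qquad
|dv_\lambda|^2\le\frac{C_2}{r}.
\end{equation}

Take a point $p$ of $\{r\le\rho\}$, and let $r_p=\lambda\varrho_p$ and $\theta_p$
be the values of $r$ and $\theta$ at $p$. Identify the nearby fibers with
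$W_{\theta_p}$ by parallel transport and put $s=\ell(\theta-\theta_p)/r_p$. Write
$v_{(\theta)}$ for the restriction of $v$ to $W_\theta$. Then, with
$\theta=\theta_p+r_ps/\ell$,
$$r_p^{-2}g_\lambda=\varrho_p^{-2}h_{\theta}+ds^2+r_p^{-2}\zeta(\varrho/R)e_0,
\qquad r_p^{-1/2}v_\lambda=\varrho_p^{-1/2}v_{(\theta)} .$$
We compare these with
$$\bar g=\varrho_p^{-2}h_{\theta_p}+ds^2,\qquad
\bar v=\varrho_p^{-1/2}v_{(\theta_p)} .$$

On all of $W$ the curvature of the fibers is $O(\varrho^{-2})$, and
$$|\nabla^k\partial_\theta^jh_\theta|=O(\varrho^{-k}),\qquad
|\nabla^k\partial_\theta^jv|=O(\varrho^{1/2-k}).$$
This follows from \eqref{eq-decay} far out on the end, and from compactness
elsewhere. So the curvature of $\bar g$ and the 2-jet of $\bar v$ at $p$ are
bounded uniformly in $p$. Each derivative in $s$ brings the factor $r_p/\ell$.
Together with \eqref{eq-e0} this shows that the differences
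$$r_p^{-2}g_\lambda-\bar g\quad\text{and}\quad r_p^{-1/2}v_\lambda-\bar v$$
and their first two covariant derivatives are $O(r_p)$ at $p$. Here norms and
derivatives refer to $\bar g$, and the constants do not depend on $p$ or
$\lambda$.

The product metric $\bar g$ is Ricci-flat. The tensor $\PP_{\bar g}\bar v$ has no
mixed components, and its $ds^2$-component is $\Delta_{\bar g}\bar v$. So lemma
\ref{sub} gives $\PP_{\bar g}\bar v\ge c\bar g$ at $p$. Therefore, if $r_p$ is
small, at the point $p$ we have
$$|\Ric(g_\lambda)|_{\bar g}=O(r_p),\qquad
r_p^{-1/2}\PP_{g_\lambda}v_\lambda\ge\frac c2\,\bar g,\qquad
r_p^{-1/2}|dv_\lambda|_{\bar g}=O(1).$$
Since $\bar g$ is close to $r_p^{-2}g_\lambda$, this proves the claim. By
\eqref{eq-conv}, $g_\lambda$ is a metric on all of $M_\lambda$ for small
$\lambda$, and \eqref{eq-est} also holds for $(g_0,v_0)$ on $\{0<r\le r_2\}$.

\smallskip
{\it Step 3. The conformal change.}
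We choose $\alpha$, then $r_1$, then $\lambda$. For small $\alpha\in(0,1)$ we have
\begin{equation}\label{eq-out}
\Ric(g_0)+\alpha\PP_{g_0}v_0-3\alpha^2|dv_0|^2g_0>\kappa g_0
\quad\text{on }L_0\setminus\Sigma .
\end{equation}
Indeed, on $\{0<r\le r_2\}$ the sum of the last two terms on the left is
nonnegative as soon as $3\alpha C_2r_2^{1/2}\le c_2$. The remaining part of
$L_0\setminus\Sigma$ is relatively compact in it.

Next choose $r_1\le r_2$ so that $\alpha c_2r^{-3/2}-4C_2r^{-1}>\kappa$ for
$0<r\le r_1$. Put $g=e^{-2\alpha v_\lambda}g_\lambda$. On $\{r\le r_1\}$ we have
$\Ric(g)>\kappa g_\lambda$ by \eqref{eq-conf} and \eqref{eq-est}. On the rest of
$M_\lambda$ the same holds for small $\lambda$ by \eqref{eq-conf},
\eqref{eq-conv} and \eqref{eq-out}. As $v_\lambda\ge0$, we have $g_\lambda\ge g$.
Thus $\Ric(g)>\kappa g$.

Finally, as $\lambda\to0$ the volume of the complement of $\{r<r_1\}$ tends to its
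volume in the metric $e^{-2\alpha v_0}g_0$. The function $v_0$ is bounded, so this
exceeds $b\Vol(L_0,g_0)$ if $\alpha$ and $r_1$ were taken small enough.
\end{proof}

\begin{corollary}\label{cor}
Let $\omega\in2\pi c_1(\EE)$ be an orbifold K\"ahler form with
$\Ric(\omega)\ge\beta\omega$, where $\beta>0$. Then for every $b<1$ the link $L$
has a metric $g$ with
$$\Ric(g)>4g,\qquad\Vol(L,g)>b\cdot\frac{\pi^3}{27}\,\beta^3a^3E^3 .$$
Such a form $\omega$ exists for some $\beta>0$.
\end{corollary}

\begin{proof}
Since $c_1(\EE)>0$, the last statement follows from Yau's theorem for orbifolds;
see \cite[\S6]{DK}.

We put on $L_0$ the usual Sasakian metric, as in \cite{BGN}. Since
$c_1(\EE)=-aE|_E$, the bundle $L_0\to\EE$ has a connection form $\vartheta$ of
period $2\pi$ with $d\vartheta=\omega/a$. Let $g_T$ be the metric of
$\omega_T=\beta\omega/6$. Put $\ell=a\beta/3$ and $g_0=g_T+\ell^2\vartheta^2$. Then
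$d(\ell\vartheta)=2\omega_T$, so $g_0$ is Sasakian. Its Ricci tensor is $4g_0$ on
vertical vectors, is $\Ric(g_T)-2g_T$ on horizontal vectors, and has no mixed part
\cite[Ch.~7]{BG}. As $\Ric(g_T)\ge6g_T$, we get $\Ric(g_0)\ge4g_0$. Moreover
$$\Vol(L_0,g_0)=2\pi\ell\cdot\frac12\Big(\frac{2\pi a\beta}{6}\Big)^2E^3
=\frac{\pi^3}{27}\,\beta^3a^3E^3 .$$

At a special point $\vartheta-d\theta$ is a $\Gamma$-invariant 1-form on $\CC^2$.
It vanishes at the origin, because $1\ne\Gamma\subset SL_2(\CC)$. So theorem
\ref{glue} applies for every $\kappa\in(0,4)$. It remains to multiply the
resulting metric by $\kappa/4$ and to take $\kappa$ close to 4.
\end{proof}

\begin{example}\label{ex1}
Let $X=\{xyz+x^7+y^7+z^7+w^{30}=0\}\subset\CC^4$. The section $\{w=0\}$ is the cusp
$T_{7,7,7}$, so $(X,0)$ is canonical by inversion of adjunction. The link $L$ is
simply connected and spin. The monodromy of the cusp has characteristic polynomial
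$p(u)=(u-1)^2(1+u+\dots+u^6)^3$. By \cite{Mi} and the Thom--Sebastiani theorem
$$|H_2(L,\ZZ)|=\prod_{u^{30}=1,\ u\ne1}|p(u)|=30^2 .$$
By \cite{Sm} this group has the form $A\oplus A$, so it is $(\ZZ/30)^2$. Koll\'ar
proved that a simply connected 5-manifold with this homology is not a Seifert
bundle over any log Del Pezzo orbifold \cite[Introduction]{Ko}. Hence $L$ is not
diffeomorphic to the link of a quasihomogeneous log terminal singularity.
Nevertheless it has a metric of positive Ricci curvature. The same holds for its
quotient by the free action of $\ZZ/7$ with weights $(1,2,4,0)$.
\end{example}

\begin{example}
Let $X=\{w^3+z^2x+wx^3+wy^5+y^n=0\}$, where $n\ge8$. This singularity is isolated.
Give $(w,z,x,y)$ the weights $(30,35,20,12)$. The first four monomials form the
leading part, which has degree 90 and is singular along the curve
$\{w=z=x^3+y^5=0\}$. So $\Sigma$ is one circle. The pair $(E,\Diff_E(0))$ of the
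weighted blow-up depends only on the leading part. By
\cite[Example 2.5]{Ku2} the blow-up is plt and this pair is exceptional.
Therefore $\EE$ is K\"ahler--Einstein by \cite[\S6]{DK}, and we can take $\beta=1$.
Here $a=7$ and $E^3=1/2800$. Thus for every $n\ge8$ and $b<1$ the link has a metric
with $\Ric(g)>4g$ and volume greater than $49\pi^3b/10800$.
\end{example}

\section{\bf Choice of the blow-up}

Put $\mathcal L=-(K_E+\Diff_E(0))$. For a prime divisor $F$ over $E$ let $A(F)$ be
its log discrepancy with respect to $(E,\Diff_E(0))$. Following \cite{BJ}, put
$$S(F)=\frac1{\mathcal L^2}\int_0^\infty\vol(\mathcal L-xF)\,dx,\qquad
\delta(\EE)=\inf_F\frac{A(F)}{S(F)} .$$
The two propositions of this section use standard methods and may be known to
specialists. We prove them in the form we need. For Fano manifolds the first one
is due to \cite{BBJ} and \cite{CRZ}.

\begin{proposition}\label{ricci}
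If $0<\beta<\min\{1,\delta(\EE)\}$, then there is an orbifold K\"ahler form
$\omega\in2\pi c_1(\EE)$ with $\Ric(\omega)\ge\beta\omega$.
\end{proposition}

\begin{proof}
Fix a K\"ahler form $\omega_0\in2\pi c_1(\EE)$. Let $\mu$ be the volume form of
mass 1 whose Ricci form is $\omega_0$. For a K\"ahler potential $u$ put
$\operatorname{MA}(u)=(\omega_0+\ddb u)^2/\int\omega_0^2$. Let $I$ be the
Monge--Amp\`ere energy, defined by $dI=\operatorname{MA}$ and $I(0)=0$. It is
concave, so $I(u)\ge\int u\operatorname{MA}(u)$.

Take a rational $\gamma$ with $\beta<\gamma<\min\{1,\delta(\EE)\}$. Let
$D=\{s_D=0\}$ be a general member of $|m\mathcal L|$, with $m$ large and divisible.
Then $(E,\Diff_E(0)+D)$ is log canonical, that is, $\ord_FD\le A(F)$ for all $F$.
So the log Fano pair $(E,\Diff_E(0)+\frac{1-\gamma}mD)$ has $\delta$-invariant at
least $(1-\frac1m)\delta(\EE)/\gamma>1$.

A log Fano pair with $\delta>1$ is uniformly K-stable \cite{BJ}. Hence it has a
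weak K\"ahler--Einstein metric \cite{LTW}, and its Ding functional is bounded from
below \cite[\S4]{BBEGZ}. For our pair this means that the integrals
$\int e^{-\gamma(u-I(u))}|s_D|^{-2(1-\gamma)/m}\mu$ are bounded. Since $|s_D|$ is
bounded above, we get
\begin{equation}\label{eq-mt}
\int e^{-\gamma(u-I(u))}\mu\le C\quad\text{for all K\"ahler potentials }u .
\end{equation}

Consider Aubin's equations $\operatorname{MA}(u_t)=e^{-tu_t}\mu$ for $0\le t<1$.
They have solutions depending smoothly on $t$ for small $t$, and these can be
continued as long as $u_t$ stays uniformly bounded \cite[\S6]{DK}. Differentiating
$\int e^{-tu_t}\mu=1$ gives $\int(u_t+t\dot u_t)\operatorname{MA}(u_t)=0$. Hence
$$\frac d{dt}\big(tI(u_t)\big)=I(u_t)-\int u_t\operatorname{MA}(u_t)\ge0,$$
and $I(u_t)\ge0$ for $t>0$. By \eqref{eq-mt} the densities $e^{-tu_t}$ are bounded in
$L^{\gamma/\beta}(\mu)$ for $t\le\beta$. By Ko\l odziej's estimate for klt pairs
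\cite{EGZ}, the oscillation of $u_t$ is then bounded. Also $u_t$ vanishes
somewhere, since $\int e^{-tu_t}\mu=1$. So the solution exists for $t=\beta$. The
form $\omega=\omega_0+\ddb u_\beta$ satisfies
$\Ric(\omega)=\beta\omega+(1-\beta)\omega_0$.
\end{proof}

We use the stable degeneration theorem in the following form.

\begin{theorem}[\cite{Bl}, \cite{X2}, \cite{LX}, \cite{XZ}]\label{sdc}
There are a log terminal affine threefold $X_0=\Spec\mathcal R$ with an effective
action of a torus $T$, and a real coweight $\xi$ of $T$, with the following
properties.
\begin{enumerate}
\item In the weight decomposition $\mathcal R=\bigoplus\mathcal R_u$ we have
$\mathcal R_0=\CC$, and $\langle u,\xi\rangle>0$ for all other weights $u$.
\item The valuation defined by $\xi$ minimizes the normalized volume at the vertex
of $X_0$.
\item Let $\eta$ be a primitive integral coweight whose ray is close enough to that
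of $\xi$. Then the quotient of the punctured cone $X_0$ by $\eta(\CC^*)$, with its
branch divisor, is the pair $(E,\Diff_E(0))$ of a plt blow-up of $(X,0)$.
\end{enumerate}
\end{theorem}

Here $\mathcal R$ is the graded ring of the minimizing valuation of $(X,0)$. The
blow-ups in (3) are given by its rational perturbations \cite[\S\S2--3]{LX}.

\begin{proposition}\label{delta}
For every $\eps>0$ there is a plt blow-up of $(X,0)$ with
$\delta(\EE)\ge(1+\eps)^{-8}$.
\end{proposition}

\begin{proof}
We differentiate the normalized volume as in \cite{LX}. The log discrepancy of the
valuation defined by a coweight $\zeta$ near $\xi$ is a linear function
$a(\zeta)$. Choose $\eta$ as in theorem \ref{sdc}(3) and rescale $\xi$, so that
$a(\eta)\le(1+\eps)a(\xi)$ and
\begin{equation}\label{eq-close}
(1+\eps)^{-1}\langle u,\xi\rangle\le\langle u,\eta\rangle\le
(1+\eps)\langle u,\xi\rangle
\end{equation}
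for all weights $u$ of $\mathcal R$. This is possible because $\mathcal R$ is
finitely generated. We may assume that $\delta(\EE)<1$. Then $\delta(\EE)$ is the
infimum of $A(F)/S(F)$ over the $T$-invariant divisors $F$
\cite[Theorem 1.2]{Zh}. Fix such a divisor.

An element $f\in\mathcal R$ of $\eta$-degree $k$ defines an effective $\QQ$-divisor
on $E$ in the class $k\mathcal L/a(\eta)$. Let $w(f)$ be the order of this divisor
along $F$. Then $0\le w(f)\le Ck$. For $\zeta\in\{\xi,\eta\}$ and $s\ge0$ the
formula
$$\sum f_u\longmapsto\min_{f_u\ne0}\big(\langle u,\zeta\rangle+s\,w(f_u)\big)$$
defines a valuation centered at the vertex. Its log discrepancy is
$a(\zeta)+sA(F)$; see \cite[\S2]{LX}. In each $\mathcal R_u$ choose a basis
compatible with the filtration by $w$. Let $e$ run over the union of these bases,
and let $u_e$ be the weight of $e$. The volume of our valuation is
$$\vol(\zeta,s)=\lim_{x\to+0}x^3\sum_e
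\exp\big(-x\langle u_e,\zeta\rangle-xs\,w(e)\big).$$
Since $w(e)\le C\langle u_e,\eta\rangle$, the functions under the limit have
uniformly bounded second derivatives in $s$. So their first derivatives converge
too, and
$$J(\zeta):=-\frac{\partial\vol}{\partial s}(\zeta,0)=
\lim_{x\to+0}x^4\sum_ew(e)\exp\big(-x\langle u_e,\zeta\rangle\big).$$
All terms of these sums are nonnegative. Hence \eqref{eq-close} gives
$$J(\eta)\le(1+\eps)^4J(\xi),\qquad\vol(\eta,0)\ge(1+\eps)^{-3}\vol(\xi,0).$$

The number of basis elements of $\eta$-degree $k$ is asymptotic to
$\vol(\eta,0)k^2/2$. The mean value of $w$ on them is asymptotic to
$kS(F)/a(\eta)$ \cite{BJ}. Therefore $J(\eta)=3\vol(\eta,0)S(F)/a(\eta)$.

By theorem \ref{sdc}(2) the function $(a(\xi)+sA(F))^3\vol(\xi,s)$ has nonnegative
derivative at $s=0$. That is, $a(\xi)J(\xi)\le3\vol(\xi,0)A(F)$. Combining these
relations we obtain
$$S(F)=\frac{a(\eta)J(\eta)}{3\vol(\eta,0)}\le
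(1+\eps)^8\,\frac{a(\xi)J(\xi)}{3\vol(\xi,0)}\le(1+\eps)^8A(F),$$
as required.
\end{proof}

\end{document}
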